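# Prophet Inequalities from Samples for Every Downward-Closed Constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rubinstein, Wang and Weinberg showed that a few samples can replace full knowledge of the distributions in the single-choice prophet inequality. Similar results have since been proved for several specific feasibility constraints. We treat arbitrary downward-closed constraints on $N$ elements.

Every ex-ante prophet inequality, and every online contention resolution scheme, can be matched to within $\varepsilon$ using $O(\varepsilon^{-2}\log(N/\varepsilon))$ samples per distribution. Values may be unbounded, and the arrival order may be fixed and known, random, or chosen by the algorithm.

For fixed and random orders, the logarithm is necessary even to preserve a constant ratio. We construct constraints on which the ratio is $1-o(1)$ with known distributions but $o(1)$ with $o(\log N)$ samples. In particular, a constant-competitive prophet inequality does not imply a constant-competitive secretary algorithm.

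For bounded values, we also show that logarithmically many samples suffice to approach the optimal online policy on every instance.

## 1. Introduction

### 1.1 Model

There are $n$ agents. Agent $t$ has a nonempty finite set $E_t$ of *options*. These sets are disjoint, and their union $E$ has size $N$. A known downward-closed family $\mathcal F\subseteq 2^E$ specifies the feasible sets. Singletons are feasible, and a feasible set contains at most one option of each agent. Let $\mathcal P$ be the convex hull of the indicator vectors of feasible sets.

Agent $t$ draws a vector $(X_e)_{e\in E_t}$ of nonnegative values with finite means from a distribution $D_t$, independently of the other agents. When the agent arrives, the algorithm sees these values and irrevocably accepts at most one of its options. The accepted set must remain feasible. The classical model is the case $|E_t|=1$, where $N=n$.

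We consider three arrival models:

- a **fixed order**, known in advance (the offline adversary of [RWW20]);
- a uniformly **random order**;
- **free order**, in which the algorithm adaptively chooses the next agent.

A *$k$-sample algorithm* does not know $D=\prod_tD_t$. Instead it receives $k$ independent draws from $D$, which we call *rows*.

The prophet's value is $\mathrm{OPT}=\mathbb E\max_{A\in\mathcal F}\sum_{e\in A}X_e$. An *ex-ante rule* picks at most one option of each agent, as a randomized function of that agent's values, so that the vector of picking probabilities lies in $\mathcal P$. Let $\mathrm{EA}$ be the supremum of the expected value picked by such rules. The prophet's choices, conditioned on one agent's values at a time, form an ex-ante rule. Hence $\mathrm{EA}\ge\mathrm{OPT}$. An *ex-ante prophet inequality* with ratio $\alpha$ says that for every $D$, an online algorithm that knows $D$ can obtain $\alpha\cdot\mathrm{EA}$.

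In *online contention resolution* [FSZ16], a vector $x\in\mathcal P$ is given. Independently, each agent has at most one *active* option, which is $e$ with probability $x_e$. An *$\alpha$-OCRS* is an online algorithm that, for every $x\in\mathcal P$, accepts a feasible set of active options containing each $e$ with probability at least $\alpha x_e$.

These two notions are equivalent, as observed by Lee and Singla [LS18]. In one direction, run the OCRS on the options picked by an ex-ante rule. In the other, give each option $e$ value $w_e$ when it is active and $0$ otherwise, and apply the minimax theorem over $w$.

### 1.2 Previous work

Azar, Kleinberg and Weinberg [AKW14] initiated the study of prophet inequalities from samples. The strongest results are specific to a class of constraints.

- **Single choice.** One sample gives the optimal ratio $1/2$ [RWW20]. In random and free order, $O_\varepsilon(1)$ samples give the optimal ratio up to $\varepsilon$ [CZ24].
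- **Matroids.** One sample gives the optimal ratio $1/2$, and the matroid secretary conjecture is true [ABH+26].
- **Combinatorial auctions.** One sample gives a constant ratio for XOS valuations [DKL+24, CD26a] and for subadditive valuations [CD26b].
- **Contention resolution.** Optimal or asymptotically optimal sample-based schemes are known for uniform matroids [DLN26]. For general matroids of rank $\rho$, a $(1/4-\varepsilon)$-OCRS can be obtained from $O_\varepsilon(\log\rho\,(\log\log\rho)^2)$ samples, even against an almighty adversary [FSZ26], improving on [FLT+24]. No constant number of samples gives a constant guarantee for all matroids [FLT+22].

For general constraints, generic bounds for learning product distributions [GHTZ21] require a number of rows at least linear in $n$. Polylogarithmic competitive ratios are known for all downward-closed constraints [Rub16, RS26, Zha26]. Those results do not compare samples with full information on a given constraint.

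To our knowledge, two questions were open. Is there a general theorem that replaces known distributions by few samples? Is there a constraint on which a constant number of samples loses more than a constant factor in the prophet inequality? The impossibility in [FLT+22] does not answer the second question, since matroids have optimal single-sample prophet inequalities.

### 1.3 Results

We answer both questions.

**Theorem 1 (logarithmically many samples suffice).** *Fix one of the three arrival models. Suppose $\mathcal F$ has an $\alpha$-OCRS, or equivalently an ex-ante prophet inequality with ratio $\alpha$. For every $\varepsilon\in(0,1)$ there is $k=O(\varepsilon^{-2}\log(N/\varepsilon))$ such that, in the same arrival model:*

1. *some $k$-sample algorithm has expected value at least $(\alpha-\varepsilon)\,\mathrm{EA}$ for every $D$;*
2. *there is an $(\alpha-\varepsilon)$-OCRS that is not given $x$ and instead sees $k$ independent draws of the set of active options.*

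The constant in the $O(\cdot)$ is absolute. For example, each ratio below is attainable up to $\varepsilon$ from $O(\varepsilon^{-2}\log(n/\varepsilon))$ samples, both as a prophet inequality and as an OCRS.

| Constraint | Order | Ratio | Full-information scheme |
|---|---|---|---|
| Matroid | fixed; random | $1/2$; $1-1/\mathrm e$ | [LS18] |
| Matching in general graphs, vertex arrivals | fixed | $1/2$ | [EFGT20] |
| Matching in general graphs, edge arrivals | fixed; random | $0.344$; $0.474$ | [MMG23] |
| Knapsack | fixed | $1/(3+\mathrm e^{-2})$ | [JMZ22] |
| Intersection of $q$ matroids | random | $1/(q+1)$ | [AW18] |

The theorem applies equally to the optimal ex-ante ratio of any constraint, whether or not that ratio is known.

**Theorem 2 (logarithmically many samples are necessary).** *For all integers $L\ge5$ and $k\ge1$ there is a downward-closed family in the classical model, with $\log N=\Theta(kL^4\log L)$, such that:*

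1. *it has a $(1-4/L)$-OCRS that works in every arrival order;*
2. *every $k$-sample algorithm obtains at most $\frac7{L-4}\,\mathrm{OPT}$ on some instance. This holds both in a certain fixed order and in random order.*

For any sample budget $o(\log N)$, we can fix an arbitrarily large $L$ and then take $k$ large enough to exceed the budget. So for fixed small $\varepsilon$, the worst-case sample complexity in Theorem 1(1) is $\Theta(\log N)$ in fixed and random order.

A secretary algorithm is in particular a random-order algorithm that uses no samples. Taking $k=1$ therefore gives constraints with prophet ratio $1-o(1)$ and secretary ratio at most $(\log N)^{-1/4+o(1)}$. Thus the matroid secretary theorem does not extend to all constraints that admit good contention resolution.

For bounded values we need no hypothesis on $\mathcal F$. Let $\mathrm{ON}$ be the value of the best online policy that knows $D$.

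**Theorem 3 (learning the optimal policy).** *Suppose all values lie in $[0,1]$ and the order is fixed or random. Let $\varepsilon\in(0,1)$ and $k\ge\varepsilon^{-2}(1+\ln N)$. The optimal policy for the product of the empirical distributions has expected value at least*
$$\mathrm{ON}-\varepsilon\,(2\,\mathbb E|A|+1),$$
*where $A$ is the set it accepts.*

This extends a single-item theorem of Jin, Kesselheim, Ma and Singla [JKMS24] to all downward-closed constraints. The extra factor $\log N$ is necessary (Section 6).

All three results concern information. We make no claim about running time, and the algorithms of Theorem 1 are obtained through the minimax theorem.

### 1.4 Ideas

Logarithmically many samples cannot estimate $D$, since most relevant events may never appear in them. For Theorem 1 we instead use minimax to put a prior on $D$. The input then becomes correlated, and an OCRS has no guarantee on correlated input.

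However, after a random number of rows, one further row barely changes a given posterior mean, even multiplicatively. This lets us couple the real input, online, with an exactly independent input, on which we run the OCRS. Conditioning on a random number of observations is borrowed from correlation rounding [Mon08, RT12]. We need a multiplicative version that survives a change of measure, in order to protect rare large values.

Theorem 2 uses a correlation that product distributions cannot imitate: the Popescu–Rohrlich box [PR94] over a finite field, analyzed through point–line incidences as in [BS15]. A list-decodable code makes the acceptance of many small elements commit the algorithm to a guess about larger ones. Instances with many value scales also underlie the lower bounds of [RS26, Zha26].

## 2. Two lemmas

For $a,b>0$ put $d(a,b)=|a-b|/(a+b)$. Note that
$$(b-a)^+\le 2b\,d(a,b).\tag{1}$$

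**Lemma 4.** *Let $M_0,\dots,M_m$ be a martingale under a probability measure $P$, with values in $[\lambda,1]$, where $\lambda>0$. For every probability measure $Q\le P/\lambda$,*
$$\mathbb E_Q\sum_{i=1}^m d(M_{i-1},M_i)^2\le3\ln(1/\lambda).$$

*Proof.* Let $U=\prod_i\frac{M_{i-1}+M_i}{2M_{i-1}}$. Each factor has conditional mean $1$ under $P$, so $\mathbb E_PU=1$. Hence $\mathbb E_Q\ln U\le\ln\mathbb E_QU\le\ln(1/\lambda)$. Also,
$$d(a,b)^2\le-\ln\bigl(1-d(a,b)^2\bigr)=2\ln\frac{a+b}{2a}+\ln\frac ab .$$
So the sum is at most $2\ln U+\ln(M_0/M_m)$, and $M_0/M_m\le1/\lambda$. ∎

**Lemma 5.** *Let $\{f_i\}$ be any family of affine functions on a finite-dimensional simplex. If every finite convex combination of the $f_i$ is nonnegative at some point, then all the $f_i$ are nonnegative at a common point.*

*Proof.* For a finite subfamily this is von Neumann's minimax theorem. The general case follows by compactness. ∎

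## 3. A finite selection problem

Fix an arrival model and an $\alpha$-OCRS. Once the scheme's coins are fixed, call $e\in E_t$ *ready* if, at the moment agent $t$ is reached, the scheme would accept $e$ were it active. A ready option can be feasibly added to the scheme's accepted set. Readiness does not depend on agent $t$'s own activation, so
$$\Pr[e\text{ is ready}]\ge\alpha\qquad\text{whenever }x_e>0.\tag{2}$$

### 3.1 Labels and scenarios

Let $C$ be a set of $K$ *labels*. Each label $c$ has a known weight $w_c\in[0,1]$ and belongs to an option $e(c)$. Every option has at least one label, so $K\ge N$. Let $C_t$ be the set of labels of agent $t$'s options. For $x\in\mathbb R^C$ write $\bar x_e=\sum_{c:e(c)=e}x_c$.

Agent $t$ arrives with a *type* $\tau_t\subseteq C_t$. The algorithm may accept one label $c\in\tau_t$. It then accepts the option $e(c)$ and earns $w_c$.

A *scenario* $\theta$ specifies, for each agent, a joint law of its type $\tau_t$ and a hidden *recommendation* $Y_t\in\tau_t\cup\{\bot\}$. Different agents are independent. We write $x^\theta_c=\Pr_\theta[Y_t=c]$ for $c\in C_t$, and require $\bar x^\theta\in\mathcal P$. The algorithm receives $k$ independent rows $W_1,\dots,W_k$ of types. It sees neither $\theta$ nor any recommendation.

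Fix positive parameters satisfying
$$\lambda\le\frac1{2K},\qquad\delta\le\frac14,\qquad k\ge\delta^{-2}\ln(1/\lambda).$$
Put $\tilde x^\theta_c=(1-K\lambda)x^\theta_c+\lambda\in[\lambda,1]$. The projection of $\tilde x^\theta$ to $\mathbb R^E$ is a convex combination of $\bar x^\theta$ and singletons, so it lies in $\mathcal P$.

### 3.2 An algorithm for a known prior

Let $\mu$ be a finitely supported prior on scenarios. The following algorithm $\mathcal A_\mu$ computes all conditional laws under $\mu$. If it meets a history that is impossible under $\mu$, it accepts nothing further.

**Initialization.** Choose $j$ uniformly from $\{0,\dots,k-1\}$ and keep only the first $j$ rows. Set
$$z=\mathbb E_\mu[\tilde x^\theta\mid W_1,\dots,W_j].$$
Then $\bar z\in\mathcal P$ and all its coordinates are positive. Start the OCRS for $\bar z$. In free order, let it choose the agents.

**When agent $t$ is reached.** Let $V$ be the algorithm's view just before seeing $\tau_t$. It consists of $j$, the retained rows, the order so far, the earlier types, and the coins used so far, including those of the OCRS. For $c\in C_t$ define
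$$q_c=\mathbb E_\mu[x^\theta_c\mid V],\qquad \tilde q_c=\mathbb E_\mu[\tilde x^\theta_c\mid V]=(1-K\lambda)q_c+\lambda.$$
Regard $q$ and $z|_{C_t}$ as distributions on $C_t\cup\{\bot\}$, giving the remaining mass to $\bot$.

1. Observe $\tau_t$ and draw $Y'$ from the conditional law of $Y_t$ given $(V,\tau_t)$.
2. With probability $\min(1,z_{Y'}/q_{Y'})$ set $Z=Y'$. Otherwise draw $Z$ from the distribution proportional to $(z-q)^+$.
3. Tell the OCRS that $e(Z)$ is active, or that nothing is active if $Z=\bot$.
4. If the OCRS accepts and $Z=Y'$, accept the label $Y'$.

The algorithm is feasible, because $Y'\in\tau_t\cup\{\bot\}$ and its accepted options form a subset of those accepted by the OCRS.

Given $\theta$, the pair $(\tau_t,Y_t)$ is independent of $V$. So under $\mu$, the law of $Y'$ given $V$ is $q$. Step 2 is the maximal coupling of $q$ and $z$. Given $V$, therefore, $Z$ has law $z|_{C_t}$, and
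$$\Pr\nolimits_\mu[Z=Y'=c\mid V]=\min(q_c,z_c).\tag{3}$$
The law of $Z$ does not depend on the online history. Hence, given the retained rows, the OCRS sees exactly the independent input it expects. By (2), every option $e$ satisfies
$$\Pr\nolimits_\mu[e\text{ is ready}\mid j,W_1,\dots,W_j]\ge\alpha.\tag{4}$$

Below, $\Pr_\nu$ and $\mathbb E_\nu$ refer to running this same algorithm $\mathcal A_\mu$ when $\theta$ is actually drawn from $\nu$.

**Lemma 6.** *Let $\nu$ be a prior with $\nu\le\mu/\lambda$. For every label $c$ and option $e$,*
$$\mathbb E_\nu\,d(z_c,\tilde q_c)\le2\delta,\tag{5}$$
$$\Pr\nolimits_\nu[e\text{ is ready}]\ge\alpha-\delta.\tag{6}$$

*Proof.* Realize all $k$ choices of $j$ on one probability space. Run $j$ uses $W_1,\dots,W_j$ as its samples and $W_{j+1}$ as its online input. Each run has its own independent coins and, in random order, its own order. Write $z^{(j)}$ and $\tilde q^{(j)}$ for the quantities of run $j$.

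For (5), let $c\in C_t$. Let $\mathcal H_j$ be the σ-field generated by the first $j$ rows and by the coins and orders of runs $0,\dots,j-1$. Let $\mathcal G_j$ be generated by $\mathcal H_j$ and the view of run $j$ when it reaches $t$. Then
$$\mathcal H_0\subseteq\mathcal G_0\subseteq\mathcal H_1\subseteq\mathcal G_1\subseteq\cdots.$$
The coins and orders of earlier runs are independent of $\theta$, the rows, and run $j$. Conditioning on them does not change the posteriors of run $j$. So
$$z_c^{(0)},\ \tilde q_c^{(0)},\ z_c^{(1)},\ \tilde q_c^{(1)},\ \dots$$
is the Doob martingale of $\tilde x^\theta_c$ under $\Pr_\mu$. Since $\Pr_\nu\le\Pr_\mu/\lambda$, Lemma 4 gives
$$\frac1k\sum_{j=0}^{k-1}\mathbb E_\nu\,d\bigl(z^{(j)}_c,\tilde q^{(j)}_c\bigr)^2\le3\delta^2 .$$
Now (5) follows from Cauchy–Schwarz.

For (6), the relative entropy of the law of $(W_1,\dots,W_k)$ under $\nu$, with respect to its law under $\mu$, is at most $\ln(1/\lambda)$. By the chain rule,
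$$\frac1k\sum_{j=0}^{k-1}\mathbb E_\nu\,\mathrm{KL}\Bigl(\Pr\nolimits_\nu[W_{j+1}\in\cdot\mid W_{\le j}]\ \Big\|\ \Pr\nolimits_\mu[W_{j+1}\in\cdot\mid W_{\le j}]\Bigr)\le\delta^2 .$$
By Pinsker's and Jensen's inequalities, the average total variation distance between these two conditional laws is at most $\delta$. Given $W_{\le j}$, run $j$ is the same randomized function of $W_{j+1}$ under both priors. Thus (4) implies (6). ∎

**Lemma 7.** *Under $\mu$, the expected weight accepted by $\mathcal A_\mu$ is at least $(\alpha-4\delta)\,\mathbb E_\mu[w\cdot x^\theta]-2K^2\lambda$.*

*Proof.* Fix a label $c$. Whether $e(c)$ is ready is determined by $V$. By (3), (4) and $\tilde q_c\le q_c+\lambda$,
$$\Pr\nolimits_\mu[c\text{ is accepted}]\ge\alpha\,\mathbb E_\mu z_c-\mathbb E_\mu(z_c-q_c)^+\ge\alpha\,\mathbb E_\mu\tilde x^\theta_c-\mathbb E_\mu(z_c-\tilde q_c)^+-\lambda .$$
The variables $z_c$ and $\tilde q_c$ have the same mean, and both are determined by $V$. Using (1),
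$$\mathbb E_\mu(z_c-\tilde q_c)^+=\mathbb E_\mu(\tilde q_c-z_c)^+\le2\,\mathbb E_\mu[\tilde q_c\,d(z_c,\tilde q_c)]=2\,\mathbb E_\mu[\tilde x_c^\theta\,d(z_c,\tilde q_c)].$$
The prior $\nu(\theta)=\mu(\theta)\,\tilde x^\theta_c/\mathbb E_\mu\tilde x^\theta_c$ satisfies $\nu\le\mu/\lambda$. By (5), the last expression is at most $4\delta\,\mathbb E_\mu\tilde x^\theta_c$. Since $|\tilde x^\theta_c-x^\theta_c|\le K\lambda$, we obtain
$$\Pr\nolimits_\mu[c\text{ is accepted}]\ge(\alpha-4\delta)\,\mathbb E_\mu x^\theta_c-2K\lambda.$$
Multiply by $w_c$ and sum over $c$. ∎

### 3.3 Removing the prior

Call an option *addable* if, when its agent is reached, adding it to the accepted set would preserve feasibility.

**Proposition 8.** *There is one $k$-sample algorithm such that, in every scenario $\theta$:*

- *(a) its expected weight is at least $(\alpha-4\delta)\,w\cdot x^\theta-8K^2\lambda$;*
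- *(b) every option is addable with probability at least $\alpha-\delta$.*

*Proof.* There are finitely many deterministic algorithms, so the randomized ones form a simplex. Each required inequality is affine on this simplex.

Consider a finite convex combination of the inequalities. Let $\mu_0$ be its normalized distribution of scenarios among inequalities of kind (a). Let $\mu_e$ be the corresponding distribution among inequalities of kind (b) for option $e$. If a kind is absent, take an arbitrary point mass. By Lemma 5, it suffices to find one algorithm that satisfies (a) on average over $\mu_0$ and, for each $e$, satisfies (b) for $e$ on average over $\mu_e$.

Use $\mathcal A_\mu$ with
$$\mu=(1-N\lambda)\mu_0+\lambda\sum_{e\in E}\mu_e .$$
We have $\mu_e\le\mu/\lambda$, and ready options are addable. So (6) gives (b).

For (a), let $\Delta(\theta)$ be the expected weight in scenario $\theta$ minus $(\alpha-4\delta)\,w\cdot x^\theta$. Always $\Delta\le2K$, and $\mathbb E_\mu\Delta\ge-2K^2\lambda$ by Lemma 7. Hence
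$$(1-N\lambda)\,\mathbb E_{\mu_0}\Delta\ge-2K^2\lambda-2KN\lambda\ge-4K^2\lambda.$$
Since $N\lambda\le1/2$, this gives (a). ∎

## 4. Proof of Theorem 1

### 4.1 Contention resolution

Take $C=E$, $\lambda=\varepsilon/(2N)$ and $\delta=\varepsilon/10$. Each $x\in\mathcal P$ defines a scenario: $\tau_t$ is the set of agent $t$'s active options, and $Y_t$ is its only member, or $\bot$ if it is empty. For each pair $(x,e)$ with $x_e>0$, we require
$$\Pr\nolimits_x[e\text{ is accepted}]/x_e\ge\alpha-\varepsilon.$$

Given a finite convex combination of these requirements, let $\mu_e$ be its normalized distribution of scenarios for option $e$. Let $\mu$ be the uniform average of the distributions $\mu_e$ that occur, and run $\mathcal A_\mu$. Then $\mu_e\le N\mu\le\mu/\lambda$.

Here $Y'=Y_t$. Given $x$, agent $t$'s activation is independent of $V$. So for $x$ in the support of $\mu_e$,
$$\Pr\nolimits_x[e\text{ is accepted}]/x_e=\mathbb E_x\bigl[\mathbf 1\{e\text{ is ready}\}\min(1,z_e/q_e)\bigr],$$
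where $q_e>0$ almost surely. By $(1-N\lambda)q_e\le\tilde q_e$ and (1),
$$\min(1,z_e/q_e)\ge(1-N\lambda)\min(1,z_e/\tilde q_e)\ge1-N\lambda-2d(z_e,\tilde q_e).$$
By Lemma 6, the average over $\mu_e$ of the required ratio is at least $\alpha-\delta-N\lambda-4\delta=\alpha-\varepsilon$. Lemma 5 now proves part 2.

### 4.2 Prophet inequalities with unbounded values

We may assume $\alpha>\varepsilon$. Put $\eta=\varepsilon/7$ and $s=\lceil\eta^{-2}\rceil$.

**Setting the scale.** Let $T$ be the largest value in the first $s$ rows. Singletons are feasible, so
$$\mathbb ET\le s\cdot\mathrm{OPT}.\tag{7}$$
Call an agent *large* if one of its values exceeds $T$. Let $\beta$ be the probability, given $T$, that a fresh row has a large agent. By exchangeability $\mathbb E\beta\le1/(s+1)\le\eta^2$. So $\beta\le\eta$ with probability at least $1-\eta$.

**The algorithm.** Let $B$ be the least integer with $(1-\eta)^B\le\eta/(Ns)$. Use labels $(e,b)$, for $e\in E$ and $0\le b\le B$, with weights $(1-\eta)^b$. A large agent has the empty type. Any other agent $t$ has type
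$$\tau_t=\{(e,b):e\in E_t,\ X_e\ge T(1-\eta)^b\}.$$
Let $\mathcal A$ be the algorithm of Proposition 8 with $\delta=\eta/4$ and $\lambda=\eta/(8K^2s)$. Since $K=N(B+1)$ is polynomial in $N/\eta$, it needs $O(\eta^{-2}\log(N/\eta))$ further rows.

Convert these rows and the online input to types, and follow $\mathcal A$ until a large agent arrives. Accept that agent's most valuable option if it is addable, and accept nothing afterwards. For the analysis, let $\mathcal A$ continue to the end.

Condition on a value of $T$ for which $\beta\le\eta$. By independence,
$$\sum_t\Pr[t\text{ is large}]\le-\ln(1-\beta)\le2\eta.$$
Define
$$S=\sum_t\mathbb E\Bigl[\mathbf 1\{t\text{ is large}\}\max_{e\in E_t}X_e\Bigr].$$
Fix any ex-ante rule. Let $v$ be its value, and let $v^-$ be the part contributed by agents that are not large. Then $v\le v^-+S$.

**When no agent is large.** Let $Y_t$ be the heaviest label in $\tau_t$ of the option picked by the rule, or $\bot$ if there is none. By downward closure this defines a scenario $\theta$. Rounding a value down to a label retains at least a $1-\eta$ fraction of it. If a non-large agent's option has no available label, its value is at most $\eta T/(Ns)$. Hence
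$$T\,w\cdot x^\theta\ge(1-\eta)v^--\eta T/s.$$
Let $R$ be $T$ times the weight accepted by $\mathcal A$. By Proposition 8(a),
$$\mathbb ER\ge(\alpha-2\eta)v^--2\eta T/s.$$
If agent $t$ is large, $R$ is at most the offline optimum over the other agents, which is independent of $t$'s values. Therefore $\mathbb E[R\cdot\mathbf 1\{\text{some agent is large}\}]\le2\eta\,\mathrm{OPT}$. When no agent is large, our algorithm earns at least $R$. So this case contributes at least
$$(\alpha-2\eta)v^--2\eta T/s-2\eta\,\mathrm{OPT}.$$

**When exactly one agent is large.** Fix $t$ and $e\in E_t$. Consider the event that $e$ is addable in the run of $\mathcal A$ and no agent other than $t$ is large. This event is independent of $t$'s values. By Proposition 8(b), it has probability at least $\alpha-\delta-\eta\ge\alpha-2\eta$. Condition on $t$'s values, apply this to its best option, and sum over $t$. This case contributes at least $(\alpha-2\eta)S$.

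**Conclusion.** The algorithm does not depend on the ex-ante rule. Adding the two cases and taking the supremum over rules gives
$$\mathbb E[\text{value}\mid T]\ge(\alpha-4\eta)\,\mathrm{EA}-2\eta T/s\qquad\text{whenever }\beta\le\eta.$$
The value is nonnegative for every other $T$. By (7), the expected value is at least
$$(1-\eta)(\alpha-4\eta)\,\mathrm{EA}-2\eta\,\mathrm{OPT}\ge(\alpha-7\eta)\,\mathrm{EA}.$$
This proves part 1. ∎

## 5. Proof of Theorem 2

Notation in this section is independent of Sections 3 and 4. Set
$$m=L^3,\qquad J=kL^4,\qquad r=2mL,\qquad B=2r^2,$$
and choose a prime $p$ with $L^4B\le p\le2L^4B$.

### 5.1 Blocks

A *block* consists of the $Jp^J$ elements $(i,a,b)$, where $i\in[J]$ is the *index*, $a\in\mathbb F_p$ is the *key*, and $b\in\mathbb F_p^{[J]\setminus\{i\}}$. Two elements $(i,a,b)$ and $(i',a',b')$ *clash* if
$$i\ne i'\quad\text{and}\quad b_{i'}+b'_i=aa'.$$
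A *permit* lists at most $B$ keys for each index. It *covers* an element if the element's key is listed for its index. A subset of the block *obeys* the permit if it has at most $m$ elements and no two of its uncovered elements clash. There are at most $2^{pJ}$ permits.

The next lemma shows that, under any product distribution, a suitable permit makes clashes rare.

**Lemma 9.** *For every nonnegative measure $x$ on a block with total mass at most $m$, there is a permit with the following property. For each uncovered $u$, the uncovered elements that clash with $u$ have total mass at most $1/L$.*

*Proof.* Call a pair $(i,a)$ *heavy* if it carries more than a $1/r^2$ fraction of the mass of index $i$. Each index has at most $r^2$ heavy keys. Let $H(u)$ be the set of elements that clash with $u$ and whose index–key pair is not heavy.

Let $u=(i,a,b)$ and $\hat u=(i,\hat a,\hat b)$ with $a\ne\hat a$. An element $(i',a',b')$ clashing with both satisfies $(a-\hat a)a'=b_{i'}-\hat b_{i'}$. So its key is determined by its index. Summing over indices,
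$$x(H(u)\cap H(\hat u))\le m/r^2.$$

Call $(i,a)$ *exposed* if $x(H(i,a,b))>1/L$ for some $b$. Suppose one index had $r$ exposed keys. By inclusion–exclusion, the corresponding $r$ sets would have a union of mass at least
$$\frac rL-\binom r2\frac m{r^2}>2m-\frac m2>m,$$
which is impossible.

List all heavy and all exposed keys. This is at most $r^2+r\le B$ keys per index. If $u$ is uncovered, then $x(H(u))\le1/L$, and $H(u)$ contains every uncovered element that clashes with $u$. ∎

In contrast, correlated elements can all clash while their keys remain unpredictable.

**Lemma 10.** *There is a random tuple $u_i=(i,a_i,b^i)$, $i\in[J]$, of pairwise clashing elements such that each $a_i$ is uniform and independent of $(u_{i'})_{i'\ne i}$.*

*Proof.* Choose the keys independently and uniformly. Independently for each pair $\{i,i'\}$, choose $(b^i_{i'},b^{i'}_i)$ uniformly among the $p$ pairs with sum $a_ia_{i'}$.

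Fix $i$ and condition on all the keys. The coordinates $b^{i'}_i$, for $i'\ne i$, are independent and uniform. They are also independent of the remaining coordinates of $(u_{i'})_{i'\ne i}$, whose law does not involve $a_i$. Thus the conditional law of $(u_{i'})_{i'\ne i}$ does not depend on $a_i$. ∎

### 5.2 The constraint

There are $L$ *levels*. Level $\ell$ consists of $g_\ell=G^{L-\ell}$ disjoint blocks, where $G=8L^4pJ$. Thus $N=Jp^J\sum_\ell g_\ell$ and $\log N=\Theta(kL^4\log L)$.

A *plan* assigns a permit to every block. Let $\Gamma_\ell$ be the set of restrictions of plans to levels $\ell+1,\dots,L$. For each $\gamma\in\Gamma_\ell$ we fix a coloring $\chi_\gamma$ of the blocks of level $\ell$ with $L$ colors.

**Lemma 11.** *The colorings can be chosen so that the following holds for every $\ell$. For every set of at least $g_\ell/L$ blocks of level $\ell$, fewer than $L^2$ members $\gamma\in\Gamma_\ell$ have a coloring $\chi_\gamma$ that omits some color on that set.*

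*Proof.* The case $\ell=L$ is trivial, since $|\Gamma_L|=1$. For $\ell<L$, choose all colors independently and uniformly.

Fix $L^2$ distinct members of $\Gamma_\ell$ and one forbidden color for each. A given block avoids all the forbidden colors with probability $(1-1/L)^{L^2}\le\exp(-L)\le1/(2L)$. By Hoeffding's inequality, at least $g_\ell/L$ blocks do so with probability at most $\exp(-g_\ell/(2L^2))$.

There are at most $(L|\Gamma_\ell|)^{L^2}$ such choices, and
$$\ln(L|\Gamma_\ell|)\le\ln L+pJ\sum_{\ell'>\ell}g_{\ell'}\le3pJg_{\ell+1}.$$
Since $g_\ell/(2L^2)=4L^2pJg_{\ell+1}$, the union bound is less than $1$. ∎

Declare a set $A$ **feasible** if there are a plan and colors $\kappa_1,\dots,\kappa_L$ such that:

- in every block, $A$ obeys the plan's permit;
- for every $\ell$, $A$ avoids the level-$\ell$ blocks that have color $\kappa_\ell$ under $\chi_{\gamma}$, where $\gamma\in\Gamma_\ell$ is the restriction of the plan.

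We say that such a plan *witnesses* $A$. This family is downward closed and contains all singletons.

### 5.3 Known distributions

Let the activation probabilities $x$ have total at most $m$ in every block. This includes every $x\in\mathcal P$. Choose the plan by Lemma 9, and choose the colors $\kappa_\ell$ uniformly at random. Discard each active element independently with probability $1/L$. Accept every other active element if the two conditions above remain true for this plan and these colors.

In any arrival order, an active element $u$ is rejected only if one of the following occurs:

1. It is discarded.
2. Its block has the forbidden color.
3. It is uncovered and clashes with an uncovered active element.
4. At least $m$ other elements of its block are active and not discarded.

The first two events each have probability $1/L$. The third has probability at most $1/L$ by Lemma 9. The count in the fourth has mean at most $m-m/L$ and variance at most $m$, so Chebyshev's inequality bounds its probability by $L^2/m=1/L$. This proves part 1.

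### 5.4 Unknown distributions

Independently in each block, draw a hidden tuple $u_1,\dots,u_J$ as in Lemma 10. These tuples determine an instance. In a block of level $\ell$, each $u_i$ independently has value
$$w_\ell=\frac1{mg_\ell}\quad\text{with probability}\quad\frac mJ=\frac1{kL},$$
and value $0$ otherwise. All other elements always have value $0$.

Each level has total expected value $1$. By Section 5.3, $\mathrm{OPT}\ge L-4$ for every choice of tuples.

The order is either uniformly random or a fixed order that presents level $1$, then level $2$, and so on. We show that every $k$-sample algorithm has expected value less than $7$, averaged over the tuples. This proves part 2.

Level $\ell$ becomes *committed* when the accepted set first meets at least $g_\ell/L$ of its blocks. At that moment, define its *list* as the set of $\gamma\in\Gamma_\ell$ for which $\chi_\gamma$ omits a color on those blocks. By Lemma 11 the list has fewer than $L^2$ members. Any plan witnessing the final accepted set restricts to a member of this list.

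Divide the accepted elements of positive value into three classes, according to the state just before they arrive.

**Class 1: the element's level is not committed.** In level $\ell$, all such elements except possibly the last lie in fewer than $g_\ell/L$ blocks. Each block holds at most $m$ accepted elements. So level $\ell$ contributes at most $1/L+1/m$, and the class contributes at most $1+L/m$.

**Class 2: the element's level is the lowest committed level.** In the fixed order, only the first level to become committed can contribute. It contributes at most $mg_\ell w_\ell=1$.

In random order, give the elements independent uniform arrival times in $[0,1]$, and divide this interval into $L$ equal windows. The lowest committed level can only decrease with time. So class 2 involves at most $2L-1$ pairs of a level and a window.

For each of the $L^2$ pairs, the total arriving value has mean $1/L$ and variance at most $w_\ell/L\le L^{-4}$. Its expected absolute deviation is therefore at most $L^{-2}$. The expected contribution of the class is at most $(2L-1)/L+L^2\cdot L^{-2}\le3$.

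**Class 3: all remaining elements.** Each of these arrives after some lower level has become committed. Call an element *predicted* if, when it arrives, it is covered by a member of the list of some committed lower level.

An unpredicted element of class 3 is uncovered by the final witnessing plan. The positive-valued elements of a block clash pairwise, so each block contains at most one such element. Their total value is at most $\sum_\ell g_\ell w_\ell=L/m$.

It remains to bound the value of predicted elements. Fix a block and an index $i$, and condition on $u_i$ having positive online value. The probability that $u_i$ is positive in some sample row is at most $km/J=1/L$.

Consider a second run with the same coins and order, in which the values of $u_i$ are replaced by $0$, both in the samples and online. The input to this run depends on the block's tuple only through $(u_{i'})_{i'\ne i}$. By Lemma 10, the entire run is independent of $a_i$. Its lists for lower levels have at most $L^3$ members in total. Together they list at most $L^3B$ keys for this block and index. So they cover $u_i$ with probability at most $L^3B/p\le1/L$.

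If $u_i$ is zero in every sample row, the two runs agree until $u_i$ arrives. Hence $u_i$ is predicted with probability at most $2/L$. The total expected value of all elements is $L$, so predicted elements contribute at most $2$.

Altogether, the expected value is at most
$$(1+L/m)+3+(L/m+2)=6+2/L^2<7.$$
This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 3

As in [JKMS24], we sum the errors of the empirical dynamic program along a martingale. The additional observation is that a union bound over feasible *outcomes* suffices, in place of one over policies.

Let $\hat D_t$ be the empirical distribution of agent $t$'s samples. Let $\hat V(U,I)$ be the optimal continuation value under $\prod_t\hat D_t$ when the agents in $U$ remain and the set $I$ has been accepted. It depends only on the samples of agents in $U$. By downward closure, it can only decrease as $I$ grows.

When $t$ arrives in state $(U,I)$, the policy offers each $e\in E_t$ with $I+e\in\mathcal F$ at the price
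$$\pi_e=\hat V(U-t,I)-\hat V(U-t,I+e)\ge0 .$$
It accepts an option maximizing $X_e-\pi_e$, provided this maximum is positive. Let
$$u_t(X)=\max\bigl(0,\ \max_e(X_e-\pi_e)\bigr)\in[0,1].$$
Write $D_t(u)$ and $\hat D_t(u)$ for the means of a function $u$ under the two distributions. Write $\mathrm{ALG}$ for the policy's expected value.

By Bellman's equation, $\hat V(U,I)$ is the mean, over the next agent $t$, of $\hat V(U-t,I)+\hat D_t(u_t)$. In the real process, the reward plus the new value of $\hat V$ has conditional mean $\hat V(U-t,I)+D_t(u_t)$. Telescoping gives
$$\mathbb E\hat V([n],\emptyset)-\mathrm{ALG}=\mathbb E\sum_t\bigl(\hat D_t(u_t)-D_t(u_t)\bigr).\tag{8}$$

Averaged over the samples, a draw from $\prod_t\hat D_t$ has law $D$. So every fixed policy has the same average value under both, and $\mathbb E\hat V([n],\emptyset)\ge\mathrm{ON}$. Since prices are nonnegative,
$$\mathbb E\sum_tD_t(u_t)\le\mathrm{ALG}\le\mathbb E|A|.\tag{9}$$

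Now condition on the arrival order and fix $I\in\mathcal F$. Let $u_t^I$ be the function used for agent $t$ when the accepted set is the part of $I$ belonging to earlier agents. It depends only on the samples of agents *after* $t$. Define
$$\Phi_I=\exp\Bigl(k\sum_t\bigl[\varepsilon\hat D_t(u^I_t)-(\varepsilon+\varepsilon^2)D_t(u^I_t)\bigr]\Bigr).$$
For any fixed function $u$ with values in $[0,1]$, convexity and $\exp(\varepsilon)-1\le\varepsilon+\varepsilon^2$ give
$$\mathbb E\exp\bigl(k\varepsilon\hat D_t(u)\bigr)\le\exp\bigl(k(\varepsilon+\varepsilon^2)D_t(u)\bigr).$$
Integrating out the agents' samples one at a time, starting with the first agent to arrive, gives $\mathbb E\Phi_I\le1$.

For the final accepted set $A$ we have $u_t=u_t^A$. By Jensen's inequality,
$$\mathbb E\bigl[\ln\Phi_A-|A|\ln N\bigr]\le\ln\sum_{I\in\mathcal F}N^{-|I|}\,\mathbb E\Phi_I\le\ln(1+1/N)^N\le1 .$$
Combining this with (8) and (9),
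$$\mathrm{ON}-\mathrm{ALG}\le\varepsilon\,\mathbb E|A|+\frac{\mathbb E|A|\ln N+1}{\varepsilon k}\le\varepsilon\,(2\,\mathbb E|A|+1).$$
This proves Theorem 3. ∎

The logarithm is needed here even when feasible sets have size at most two. Take $M$ disjoint pairs, and let a set be feasible if it lies within one pair. The first elements of all pairs arrive first and have value $1$. Each second element is a fair bit, except in one uniformly chosen pair, where it is always $1$. Then $\mathrm{ON}=2$.

The likelihood ratio of the samples against all-fair bits is at most $2^k$. So a $k$-sample algorithm accepts the special pair's first element with probability at most $2^k/M$. Its expected value is at most $3/2+2^{k-1}/M$, which is at most $7/4$ when $k\le\log_2M-1$.

## 7. Open problems

Theorem 1 preserves the optimal ex-ante ratio. The optimal ratio against $\mathrm{OPT}$ can be larger, and for unbounded values we do not know whether polylogarithmically many samples always preserve it. Our proof also does not cover adversarial orders that are unknown in advance. Finally, Theorem 2 does not apply to free order, where a constant number of samples might always suffice.
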